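\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\var}[1]{\langle #1\rangle}

\begin{document}

\title[Positive Einstein manifolds of small diameter]
{Positive Einstein manifolds of small diameter in dimension four and higher}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
It is shown that in every dimension $n\ge4$ there are closed simply connected Einstein manifolds with $\Ric(g)=g$ and arbitrarily small diameter. Thus the lower diameter bound for nontrivial compact shrinking Ricci solitons has no counterpart for Einstein metrics, even on four-manifolds, and a conjecture of Collins, Jafferis, Vafa, Xu and Yau fails in all these dimensions. The proof joins periodic arrays of Schwarzschild metrics, through long Kasner necks, to the vertices of a regular polyhedron.
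\end{abstract}

\keywords{Einstein metric, shrinking Ricci soliton, diameter bound, collapsing}
\subjclass{Primary 53C25, Secondary 53C21}

\maketitle

\section{Introduction}

The purpose of this paper is to show that closed Einstein manifolds with Einstein constant $1$ have no lower diameter bound in any dimension $n\ge4$. The question is raised by the theory of Ricci solitons, which also enters the proof.

\begin{definition}
A metric $g$ on a closed connected manifold is a \textbf{Ricci soliton} with constant $\gamma\in\R$ if
\begin{equation}\label{soliton}
\Ric(g)+\tfrac12\mathcal L_Xg=\gamma g
\end{equation}
for some vector field $X$. It is \textbf{shrinking} if $\gamma>0$, and \textbf{trivial} if $\Ric(g)=\gamma g$.
\end{definition}

Write $d_g$ for the diameter. A compact soliton is gradient \cite{Perelman}, and it is trivial if $\gamma\le0$ \cite{Hamilton,Ivey}. Futaki and Sano \cite{FS} proved that a nontrivial compact gradient shrinking soliton has $d_g\ge10\pi/(13\sqrt\gamma)$. The constant was improved in \cite{AN,FLL}. Together these results give a gap theorem for compact solitons:
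\begin{equation}\label{gap}
\gamma\, d_g^2<(10\pi/13)^2\quad\Longrightarrow\quad \Ric(g)=\gamma g.
\end{equation}
This leaves open whether the trivial shrinking solitons also obey a lower diameter bound. Collins, Jafferis, Vafa, Xu and Yau \cite[Conjecture 1]{CJVXY} conjectured that they do: if $\Ric(g)=(n-1)g$, then $d_g$ should be bounded below, and the first nonzero eigenvalue of the Laplacian bounded above, in terms of $n$ alone. Their evidence includes K\"ahler--Einstein manifolds, quotients of spheres and the bound for nontrivial solitons. We prove the opposite.

\begin{theorem}\label{main}
For every $n\ge4$ there are closed simply connected $n$-dimensional Riemannian manifolds with $\Ric(g)=g$ and arbitrarily small diameter. In dimension four, for every sufficiently large integer $N$ the connected sum of $8N-1$ copies of $S^2\times S^2$ has a metric with
$$
\Ric(g)=g,\qquad d_g\le\frac{C}{\log N},
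$$
where $C$ is independent of $N$.
\end{theorem}

The first nonzero eigenvalue is at least $\pi^2/d_g^2$ by \cite{ZY}, so both halves of the conjecture fail. The range of dimensions is optimal, since for $n=2,3$ such a manifold is a round sphere.

For $n\ge9$ our examples are products. The remaining five dimensions correspond to the five regular polyhedra. The last two columns of the following table are explained in section \ref{sec:approx}.
\begin{center}
\begin{tabular}{c|l|c|l|c}
$n$ & polyhedron & vertices $k$ & $n-2$ objects permuted & $\ell$\\ \hline
4 & cube & 8 & two inscribed tetrahedra & 1\\
5 & octahedron & 6 & three diagonals & 2\\
6 & tetrahedron & 4 & four vertices & 3\\
7 & dodecahedron & 20 & five inscribed cubes & 3\\
8 & icosahedron & 12 & six diagonals & 5
\end{tabular}
\end{center}

\begin{theorem}\label{poly}
Let $4\le n\le8$, and let $\Sigma$ be the surface of the corresponding polyhedron, with its intrinsic metric and with area $|\Sigma|$. For all large $N$ there are closed simply connected $n$-manifolds $(M_N,g_N)$ with $\Ric(g_N)=\gamma_Ng_N$ which converge to $\Sigma$ in the Gromov--Hausdorff sense, and
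\begin{equation}\label{asymp}
\gamma_N=(1+o(1))\,\frac{4\pi(k-2)(\ell+1)}{(n-2)\,\ell\,|\Sigma|}
\left(\frac{\log\frac{k}{k-2}}{\log N}\right)^2 .
\end{equation}
\end{theorem}

Theorem \ref{main} also shows that the constant of Futaki and Sano cannot be replaced by one which grows with the dimension.

\begin{corollary}\label{cor}
Let $D_n$ be the infimum of $\sqrt\gamma\,d_g$ over nontrivial compact shrinking solitons of dimension $n$. Then $D_{n+j}\le D_n$ for all $j\ge4$. In particular $10\pi/13\le D_n\le D_4<\infty$ for all $n\ge8$.
\end{corollary}

Let us compare these results with earlier work. Positive Einstein metrics on infinitely many four-manifolds, including connected sums of $S^2\times S^2$, were found recently by Ozuch \cite{Ozuch}, Li and Sun \cite{LS}, Chu and Stern \cite{CS}, and Broder and Lafuente (see the introduction of \cite{CS}). Ozuch's examples collapse to a disc, and Li and Sun prove that toric positive Einstein four-manifolds do satisfy a lower diameter bound \cite[Proposition 3.6]{LS}. Our construction uses only finite symmetry groups. In physics the problem is known as scale separation for Freund--Rubin solutions, and the relevant dimensions are $4$, $5$ and $7$. Seven-dimensional candidates based on approximate solutions were proposed in \cite{CJVVW,VH}. We make no claim about the stability of our metrics.

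Our starting point is the periodic Schwarzschild metric of Myers \cite{Myers} and Korotkin and Nicolai \cite{KN}, whose end is a Kasner metric. If the mass per period $\alpha$ is small, this end looks at every scale like the product of a flat two-dimensional cone and a flat torus. The cone angle is not constant, however. It decreases from $2\pi$ to any prescribed smaller value over a range of scales whose logarithm is of order $\alpha^{-2}$. Such an end can therefore fill in a vertex of $\Sigma\times\T^{n-2}$. The vertices absorb all the curvature of the two-sphere, and an Einstein constant of order $\alpha^2$ is left over.

The proof has two steps. In the first we glue these pieces and obtain a Ricci soliton of bounded diameter with a small constant of unknown sign. Asking only for a soliton frees the Kasner exponents from one constraint, and this gives exactly as many parameters as there are obstructions. In the second step (\ref{gap}) shows that the soliton is Einstein, and a flux computation gives (\ref{asymp}). Several of the techniques are borrowed. Schwarzschild metrics were used for surgery under Ricci curvature bounds by Anderson \cite{Anderson}. Cancelling a cokernel by geometric parameters follows Kapouleas \cite{Kapouleas}. The weighted blow-up argument is of the kind used in \cite{HSVZ}. The removal of a gauge term by excluding solitons appears, for example, in \cite{HKW}.

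Section \ref{sec:schw} contains a vanishing lemma on the Schwarzschild manifold. We build approximate solitons in section \ref{sec:approx} and correct them in section \ref{sec:linear}. The results stated above are proved in section \ref{sec:proof}.

\section{Static deformations of the Schwarzschild metric}\label{sec:schw}

We write $\Delta=\tr\nabla^2$, $\delta^*\omega=\frac12\mathcal L_{\omega^\sharp}g$ and $Bh=-\dv h+\frac12d\tr h$. Let $L$ be one half of the Lichnerowicz Laplacian, so that $L=\frac12\nabla^*\nabla$ on a flat manifold. The linearization of the Ricci tensor at any metric is \cite[1.174]{Besse}
\begin{equation}\label{linric}
\Ric'(h)=Lh-\delta^*Bh.
\end{equation}

Let $\ell\ge1$. For a function $\phi$ of $y\in\R^{\ell+2}$ with $|\phi|<1$ put
$$
\mathcal G(\phi)=\Bigl(\frac{1-\phi}{1+\phi}\Bigr)^2d\tau^2+(1+\phi)^{4/\ell}|dy|^2 .
$$
The term linear in $\phi$ is $4\phi(-d\tau^2+|dy|^2/\ell)$, which is annihilated by $B$. By (\ref{linric}),
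\begin{equation}\label{linharm}
\text{the part of $\Ric(\mathcal G(\phi))$ linear in $\phi$ vanishes if $\phi$ is harmonic.}
\end{equation}
Now take $\phi=(\mu/|y|)^\ell$ on $|y|\ge\mu$, give $\tau$ the period $\tau_0=4^{1+1/\ell}\pi\mu/\ell$, and collapse the $\tau$-circles over $|y|=\mu$. The result is the Riemannian Schwarzschild metric, a smooth complete Ricci-flat metric on $\R^2\times S^{\ell+1}$. The group $O(2)$ acts on $\tau$. Its fixed set $\{|y|=\mu\}$ is called the bolt.

The next lemma is a form of the perturbative uniqueness of static black holes, compare \cite{Kodama}. We prove it using the conformal variables of Agostiniani and Mazzieri \cite{AM}.

\begin{lemma}\label{schw}
Let $h$ be a symmetric $2$-tensor on the Schwarzschild manifold with $Lh=0$ and $|h|=O(|y|^{-1/4})$. Suppose that $h$ is invariant under $O(2)$ and under a finite group $K\subset O(\ell+2)$ which fixes no nonzero vector. Then $h=0$.
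\end{lemma}

\begin{proof}
Let $g$ be the Schwarzschild metric, scaled so that $4\mu^\ell=1$. Elliptic estimates give $\nabla^jh=O(|y|^{-1/4-j})$. Since $g$ is Ricci-flat, $\tr h$ and $\dv h$ are annihilated by $\nabla^*\nabla$. They decay, so they vanish. Hence $Bh=0$ and $\Ric'(h)=0$. We first show that $h$ is a Lie derivative of $g$.

By $O(2)$-invariance, $g+\epsilon h=V^2d\tau^2+\bar g$ with $V$ and $\bar g$ smooth on $\{|y|\ge\mu\}$. Smoothness along the bolt forces $V=0$ and $|dV|_{\bar g}=2\pi/\tau_0$ there. Put
$$
s=\log\frac{1+V}{1-V},\qquad \tilde g=(1-V^2)^{2/\ell}\bar g,\qquad P=|ds|_{\tilde g}^2=\frac{4|dV|^2_{\bar g}}{(1-V^2)^{2+2/\ell}} .
$$
These are defined on any compact set when $\epsilon$ is small. A dot will denote the derivative at $\epsilon=0$. In terms of $\tilde g$ the Ricci-flat equations read \cite{AM}
\begin{equation}\label{static}
\Delta s=0,\qquad \Ric-\coth s\,\nabla^2s+\frac1\ell\,ds^2=\frac P\ell\,\tilde g,
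\end{equation}
and Bochner's formula gives $\Delta P-\coth s\,\nabla P\cdot\nabla s=2|\nabla^2s|^2$. All these equations hold to first order in $\epsilon$.

At $\epsilon=0$ we have $s=\ell\log(|y|/\mu)$ and $\tilde g=\ell^{-2}ds^2+g_{S}$, where $g_S$ is the unit metric on $S^{\ell+1}$. In particular $P=\ell^2$ and $\nabla^2s=0$. Therefore
$$
\Delta\dot P-\coth s\,\nabla\dot P\cdot\nabla s=0 .
$$
The function $\cosh s$ solves the same equation. We have $\dot P=0$ at $s=0$, and $\dot P=O(|y|^{\ell-1/4})=o(\cosh s)$ at infinity. Comparison with small multiples of $\cosh s$ gives $\dot P=0$.

Choose a vector field $X$ on $[0,\infty)\times S^{\ell+1}$, smooth up to the boundary, such that $ds(X)=\dot s$ and $\kappa:=\dot{\tilde g}-\mathcal L_X\tilde g$ has no mixed components. Its tangential part is found by integrating in $s$. Since $\dot P=0$, the $ds^2$-component of $\kappa$ vanishes too. Thus $\kappa=\kappa(s)$ is a family of tensors on the sphere. The first equation of (\ref{static}) and the mixed part of the second say that $j=\partial_s\kappa$ is trace-free and divergence-free. The tangential part says
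\begin{equation}\label{tang}
\tfrac12\ell^2(\partial_sj+\coth s\;j)=\Ric'_{g_S}(\kappa)-\ell\kappa .
\end{equation}
Letting $s\to0$ gives $j(0)=0$. Differentiating gives
$$
\ell^2\bigl(\partial_s^2j+\coth s\,\partial_sj-\sinh^{-2}s\;j\bigr)=(\nabla^*\nabla+2)j .
$$
Hence $I(s)=\int_{S^{\ell+1}}|j|^2$ satisfies $I''+\coth s\,I'\ge4I/\ell^2$.

The tensor $\kappa(s)$ differs from the tangential part of $(1-V^2)^{2/\ell}\dot{\bar g}$ by a function times $g_S$ and a Lie derivative of $g_S$. So these two tensors have the same transverse trace-free part, and the decay of $h$ and $\nabla h$ gives $I(s)\to0$ as $s\to\infty$. By the maximum principle $j=0$. Now (\ref{tang}) says that $\kappa$ is an infinitesimal Einstein deformation of the round sphere, independent of $s$. It is therefore a Lie derivative of $g_S$ \cite[Chapter 12]{Besse}. After changing $X$ accordingly, we have $h=\mathcal L_Xg$ away from the bolt, with $X$ bounded near the bolt.

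The usual expression for $\nabla^2X$ in terms of $\nabla(\mathcal L_X\bar g)$ and the curvature gives
$$
|\nabla^2X|\le C|y|^{-5/4}+C|y|^{-3}|X| .
$$
Integration along rays yields $X=O(|y|)$ and $\nabla X=O(1)$. Then $\partial^2X=O(|y|^{-5/4})$ in Cartesian coordinates. So $X=Ay+O(|y|^{3/4})$ for a constant matrix $A$, with the corresponding bounds on two derivatives. Since $h$ decays, $A$ is skew. We subtract the Killing field $Ay$ and then average $X$ over $K$.

The equation $Bh=0$ means $\nabla^*\nabla X=0$. Hence the Euclidean Laplacian of $X$ is $O(|y|^{-9/4})$. Subtracting a Newtonian potential of size $O(|y|^{-1/4})$ leaves a harmonic vector field of sublinear growth near infinity. Thus $X$ tends to a constant vector, which is fixed by $K$ and so is zero. Finally $|X|^2$ is bounded and subharmonic away from the bolt. The bolt has codimension two, so it is removable. The maximum principle gives $X=0$, and hence $h=0$.
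\end{proof}

\section{Approximate solitons over a regular polyhedron}\label{sec:approx}

Fix a row of the table and put $m=n-2$. The cone angle at each vertex of $\Sigma$ is $2\pi\beta$, where $\beta=1-2/k\in[\frac12,1)$. We scale $\Sigma$ so that the vertices have disjoint neighborhoods on which
$$
g_\Sigma=e^{2\beta r}(dr^2+d\theta^2),\qquad -\infty<r\le1,\quad \theta\in\R/2\pi\Z .
$$
The rotation group $H$ of $\Sigma$ permutes the $m$ objects in the table transitively. In this way it acts on $\{1,\dots,m\}$ and on $\R^m$. Fix a vertex $o$. Its stabilizer $H_o$ is cyclic of order $\nu\ge3$. We number the objects so that the orbits of $H_o$ are $\{1\}$, a set $J$ with $\ell$ elements, and, for the dodecahedron only, one further fixed index $i_0$. In the other four cases all terms involving $i_0$ are to be omitted.

Let $\T^m=(\R/N\Z)^m$, with coordinates $x_i$. Let $G$ be the finite group acting on $\Sigma\times\T^m$ which is generated by $H$, the steps $x_i\mapsto x_i+1$ and the reflections $x_i\mapsto-x_i$. Every construction below is described at $o$ and carried to the other vertices by $H$.

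For a function $U=(\psi,u)$ with values in $\R\oplus\R^m$ we write
$$
g[U]=e^{2\psi}(dt^2+d\theta^2)+\sum_ie^{2u_i}dx_i^2,\qquad \sigma(U)=\sigma(u)=\sum_iu_i .
$$
For a metric $g_B+\sum e^{2u_i}dx_i^2$ over a surface and $Y=(Y_0,\dots,Y_m)$, put
$$
\var Y=2Y_0\,g_B+2\sum_iY_i\,e^{2u_i}dx_i^2 .
$$
This is the variation of $g[U]$ in the direction $Y$. If the metric is a flat product and $Y$ is a function on the surface, then $B\var Y=d\sigma(Y)$. So (\ref{linric}) gives
\begin{equation}\label{flat}
\Ric'\var Y+\nabla^2\sigma(Y)=L\var Y=-\tfrac12\var{\Delta Y}.
\end{equation}

Let $E\subset\R\oplus\R^m$ be the subspace fixed by $H_o$, where the action on $\R$ is trivial. Let $E_0\subset\R^m$ be the space of $H_o$-fixed vectors with $\sigma=0$. Define $q\in E_0$ by
$$
q_1=1,\qquad q_j=-1/\ell\quad(j\in J),\qquad q_{i_0}=0,
$$
and put $\hat q=(-1/\ell,q)\in E$. The construction depends on a parameter
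$$
p=(\xi,\eta,\zeta)\in\mathcal P:=E\oplus\R\oplus E_0,\qquad |p|\le p_0,
$$
where $p_0$ is a small constant. We write $\xi=(\xi_0,\bar\xi)$ with $\bar\xi\in\R^m$. Note that
\begin{equation}\label{count}
\dim\mathcal P+1=2\dim E .
\end{equation}
A small number $\alpha>0$ and three numbers $R$, $\bar u$, $u^*_{i_0}$ will be determined from $N$ and $p$ in Proposition \ref{match}. All constants are independent of $N$ and $p$.

\subsection*{The caps}
Put $z=e^{t+i\theta}$ and $y=(z,(x_j)_{j\in J})\in\R^{\ell+2}$. Let $\Gamma$ be the Green function of $\R^2\times(\R/\Z)^\ell$, viewed as a periodic function of $y$. Its regular part at $0$ is even, so we can normalize it by $\Gamma=|y|^{-\ell}+O(|y|^2)$. Its Fourier expansion gives
$$
\Gamma=-\kappa_0t+\Gamma_\infty+\tilde\Gamma\qquad(t\ge0).
$$
Here $\kappa_0>0$ and $\Gamma_\infty$ are constants, and $\tilde\Gamma$ is harmonic and decays exponentially in $|z|$ with all derivatives. Define $\mu$ by $2\kappa_0\mu^\ell=\alpha$.

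Fix a smooth function $\chi:\R\to[0,1]$ which is $0$ on $(-\infty,1]$ and $1$ on $[2,\infty)$. Let $\phi$ be the periodic function which equals $\mu^\ell\Gamma$ at distance at least $3\mu$ from the lattice $\{0\}\times\Z^\ell$, and which near $0$ is
$$
\phi=\mu^\ell|y|^{-\ell}+\mu^\ell\chi(|y|/\mu-1)\,(\Gamma-|y|^{-\ell}).
$$
From $\{|z|\le e^3\}\times\T^m$ remove the points where $y$ is at distance less than $\mu$ from the lattice, and collapse the $x_1$-circles along the new boundary. With $\tau=\tau_0x_1/N$, the metric
$$
g^{\rm cap}=\mathcal G(\phi)+e^{2u^*_{i_0}}dx_{i_0}^2
$$
is smooth on the resulting manifold. Put $u_1^*=\log(\tau_0/N)$, $u_j^*=0$ for $j\in J$, and $U_0=(0,u^*)-2\mu^\ell\Gamma_\infty\hat q$. For $0\le t\le3$ we have $g^{\rm cap}=g[U^{\rm cap}]$ with
\begin{equation}\label{Ucap}
U^{\rm cap}=U_0+\bigl((1,0)+\alpha\hat q\bigr)t-2\mu^\ell\tilde\Gamma\hat q+O(\alpha^2).
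\end{equation}

\subsection*{The necks}
Put
$$
(b,a)=(1,0)+\alpha(\hat q+\xi),\qquad \varepsilon=\sqrt{b^2+|a|^2}-b,\qquad s(t)=\frac{\log(1+\varepsilon t)}\varepsilon,
$$
$$
U^K=(\psi^K,u^K)=U_0+(b,a)\,s(t),\qquad f^K=(\sigma(a)-\varepsilon)\,s(t).
$$

\begin{lemma}\label{kasner}
The metric $g[U^K]$ satisfies $\Ric+\nabla^2f^K=0$.
\end{lemma}

\begin{proof}
A constant multiple $\varrho$ of $e^{(b+\varepsilon)s}$ is an arclength parameter in the $t$-direction. The lengths of the $m+1$ circles are proportional to $\varrho^{\pi_i}$, where $(\pi_0,\dots,\pi_m)=(b,a)/(b+\varepsilon)$. By the choice of $\varepsilon$ we have $\sum\pi_i^2=1$. With $\Pi=\sum\pi_i-1$, the Ricci eigenvalues are $\Pi/\varrho^2$ in the radial direction and $-\pi_i\Pi/\varrho^2$ along the circles. These are the eigenvalues of $-\nabla^2(\Pi\log\varrho)$, and $f^K-\Pi\log\varrho$ is constant.
\end{proof}

The apparent cone angle at $t$ is $2\pi\partial_t\psi^K=2\pi b/(1+\varepsilon t)$. We stop the neck at the value $t=T$ defined by
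\begin{equation}\label{defT}
\frac b{1+\varepsilon T}=\beta+\alpha\eta .
\end{equation}
The quotient $\varepsilon/\alpha^2$ extends smoothly to $\alpha=0$, with value $|q+\bar\xi|^2/2>0$. Hence $T$ and $s(T)$ are comparable to $\alpha^{-2}$.

\subsection*{The center}
Attach the vector $\beta q$ to $o$, and its images under $H$ to the other vertices. The sum of these $k$ vectors is $H$-invariant and has $\sigma=0$, so it vanishes. Hence there is a unique harmonic function $v$ from $\Sigma\setminus\{\text{vertices}\}$ to $\R^m$ with mean zero and with these vectors as the coefficients of logarithmic poles. By uniqueness, $v$ is $H$-equivariant and $\sigma(v)=0$. Near $o$,
$$
v=\beta q\,r+v_\infty+\tilde v,\qquad v_\infty\in E_0,\quad\tilde v=O(e^r).
$$
Put
$$
g^{\rm cen}=R^2g_\Sigma+\sum_ie^{2(\bar u+\alpha v_i)}dx_i^2 .
$$
Near $o$ we set $r=t-T$ and write $g^{\rm cen}=g[U^{\rm cen}]$. We require
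\begin{equation}\label{matching}
U^K(T)=\bigl(\log R,\ \bar u(1,\dots,1)+\alpha(v_\infty+\zeta)\bigr).
\end{equation}

\begin{proposition}\label{match}
If $p_0$ is small and $N$ is large, then (\ref{matching}) has a unique solution $(\alpha,R,\bar u,u^*_{i_0})$ with $\alpha$ small. It depends continuously on $p$. Moreover $\alpha$ is comparable to $1/\log N$, we have $u^*_{i_0}\le-1/(C\alpha)$, and
\begin{equation}\label{alpha}
\alpha\log N\to2\log(1/\beta)\qquad\text{as } N\to\infty,\ p\to0 .
\end{equation}
\end{proposition}

\begin{proof}
Fix $j\in J$ and subtract the $u_j$-component of (\ref{matching}) from the $u_1$-component. This gives $\log N=(a_1-a_j)s(T)+\log\tau_0+O(\alpha)$, which has the form
$$
\log N=\frac{\Theta(\alpha,p)}\alpha+\frac1\ell\log\alpha
$$
with $\Theta$ smooth near $(0,0)$. Since $q_1-q_j=|q|^2=1+1/\ell$, we have $\Theta(0,0)=2\log(1/\beta)>0$. For small $\alpha$ the right side has negative derivative in $\alpha$, and it tends to $\infty$ as $\alpha\to0$. This determines $\alpha$ and proves the assertions about it.

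The difference of the components $u_{i_0}$ and $u_j$ determines
$$
u^*_{i_0}=-(a_{i_0}-a_j)s(T)+O(\alpha),
$$
and $a_{i_0}-a_j\ge\alpha/(2\ell)$ if $p_0$ is small. The two remaining equations determine $R$ and $\bar u$.
\end{proof}

\subsection*{The glued metric}
Let $M=M_N$ be the union of the $k$ caps $\{|z|\le1\}$, the $k$ necks $\{0\le t\le T\}$, and the center. The center is the part of $\Sigma\times\T^m$ outside the sets $\{r<0\}$. Put $\chi_\alpha(t)=\chi(t)\chi(2|\log\alpha|-t)$. On the necks define
\begin{align*}
U={}&(1-\chi(t))\,U^{\rm cap}+\chi(t)\chi(T-t)\,U^K+(1-\chi(T-t))\,U^{\rm cen}\\
&-2\mu^\ell\chi_\alpha(t)\,\tilde\Gamma\hat q+\alpha\chi_\alpha(T-t)\,(0,\tilde v),\\
f={}&\chi(t)\chi(T-t)f^K+(1-\chi(T-t))f^K(T).
\end{align*}
We call the last two terms of $U$ the tails. Let $g$ be $g^{\rm cap}$ on the caps, $g[U]$ on the necks and $g^{\rm cen}$ on the center. Extend $f$ by constants. Then $g$ and $f$ are smooth and $G$-invariant.

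Define a length scale $\rho$ and a weight $w$ as follows.
\begin{center}
\begin{tabular}{c|ccc}
 & cap & neck & center\\ \hline
$\rho$ & $\operatorname{dist}(y,\{0\}\times\Z^\ell)$ & $e^{\psi^K(t)}$ & $R$\\
$w$ & $\rho^{-1/4}$ & $e^{-\min(t,T-t)/4}$ & $1$
\end{tabular}
\end{center}
On the necks we have
\begin{equation}\label{slow}
\tfrac13\le\partial_t\psi^K\le2,\qquad \partial_tu^K=O(\alpha),\qquad\partial_tf=O(\alpha),
\end{equation}
and the higher derivatives of $U^K$ and $f$ are $O(\alpha)$. It follows that
\begin{equation}\label{weights}
\rho^2/R^2\le Cw,\qquad w\le C\alpha^{-1/4}\qquad\text{on }M .
\end{equation}

For each $x\in M$, the curvature of $\rho(x)^{-2}g$ and its derivatives are uniformly bounded on a ball of fixed radius about $x$. On this ball $\rho$ and $w$ vary by bounded factors. We compute H\"older norms for $\rho(x)^{-2}g$ after pulling back by the exponential map to a ball $B_x\subset T_xM$ of fixed small radius. Let $\mathcal X$ and $\mathcal Y$ be the spaces of $G$-invariant symmetric $2$-tensors of class $C^{2,1/2}$ and $C^{0,1/2}$, with norms
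$$
\|h\|_{\mathcal X}=\sup_x\frac{\|\rho(x)^{-2}h\|_{C^{2,1/2}(B_x)}}{w(x)},\qquad
\|S\|_{\mathcal Y}=\sup_x\frac{\|S\|_{C^{0,1/2}(B_x)}}{w(x)} .
$$
Thus $|h|_g\le Cw\|h\|_{\mathcal X}$ and $|S|_g\le Cw\rho^{-2}\|S\|_{\mathcal Y}$.

For $(\xi,\eta,\zeta)\in\mathcal P$ put
$$
Y^{\rm cap}=\chi(t)\,t\,\xi,\qquad Y^{\rm cen}=\chi(-r)\,(\eta r,\ \beta\bar\xi r+\zeta),
$$
$$
Z(\xi,\eta,\zeta)=-\tfrac12e^{-2\psi}\var{\partial_t^2Y^{\rm cap}+\partial_t^2Y^{\rm cen}} .
$$
For the given metric $g$, this defines a uniformly bounded linear map $Z:\mathcal P\to\mathcal Y$. Its values are supported where $t\in[1,2]\cup[T-2,T-1]$.

\begin{proposition}\label{error}
The tensor $\mathcal E=\Ric(g)+\nabla^2f-\alpha Z(p)$ satisfies $\|\mathcal E\|_{\mathcal Y}\le C\alpha^{7/5}$.
\end{proposition}

\begin{proof}
Each estimate below also holds for derivatives taken at the scale $\rho$.

In a cap, $\mathcal E=\Ric(g)$, and this vanishes for $\rho\le2\mu$. For $2\mu\le|y|\le\frac12$ write $\phi=\phi_0+\phi_1$, where $\phi_0=(\mu/|y|)^\ell$ and $\phi_1=O(\alpha\rho^2)$. Recall that $\mathcal G(\phi_0)$ is Ricci-flat. So $\rho^2|\mathcal E|\le C\alpha\mu^2$ for $\rho\le3\mu$. For $\rho\ge3\mu$ the function $\phi_1$ is harmonic, and (\ref{linharm}) gives
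$$
\rho^2|\mathcal E|\le C\cdot\alpha\rho^{-\ell}\cdot\alpha\rho^2\le C(\alpha^2+\alpha\mu^2).
$$
In the rest of the region $t\le3$, $\phi$ is harmonic and $O(\alpha)$, so $\Ric(g^{\rm cap})=O(\alpha^2)$. Since $\ell\le5$, we have $\alpha\mu^2\le C\alpha^{7/5}$.

Since $v$ is harmonic and $\sigma(v)=0$, (\ref{flat}) gives $R^2|\Ric(g^{\rm cen})|\le C\alpha^2$ outside the sets $\{r<-3\}$.

For $0\le t\le3$, (\ref{Ucap}) gives
$$
U=U^{\rm cap}+\alpha Y^{\rm cap}+O(\alpha^2),\qquad f=\alpha\sigma(Y^{\rm cap})+O(\alpha^2).
$$
By (\ref{defT}), $\partial_tU^K(T)=(\beta+\alpha\eta,\ \alpha\beta(q+\bar\xi))+O(\alpha^2)$. With (\ref{matching}) this gives, for $T-3\le t\le T$,
$$
U=U^{\rm cen}+\alpha Y^{\rm cen}+O(\alpha^2),\qquad f=f^K(T)+\alpha\sigma(Y^{\rm cen})+O(\alpha^2).
$$
In both regions $g$ is within $O(\alpha)$ of a flat product, so (\ref{flat}) gives $\rho^2|\mathcal E|\le C\alpha^2$.

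For $2\le t\le T-2$ only the tails contribute, by Lemma \ref{kasner}. Put $t_*=\min(t,T-t)$. Each tail is $O(\alpha e^{-t_*})$. On its support $g[U^K]$ is within $O(\alpha t_*)$ of the flat product at the nearer end of the neck, and $\rho|df|=O(\alpha)$. Where $\chi_\alpha(t_*)=1$, the tail solves the linearized Ricci-flat equation on that flat product, by (\ref{linharm}) or (\ref{flat}). There we get $\rho^2|\mathcal E|\le C\alpha^2t_*e^{-t_*}$. Where the tail is cut off, $t_*\ge2|\log\alpha|-2$, so the tail itself is $O(\alpha^2e^{-t_*/2})$. Both bounds are at most $C\alpha^2w$.
\end{proof}

\section{Uniform estimates for the Lichnerowicz Laplacian}\label{sec:linear}

We now correct $g$ to a Ricci soliton. The result is Theorem \ref{exist} at the end of the section.

For $h\in\mathcal X$ and $t$ near $T/2$, let $Y_h(t)$ be the average over $\theta$ and $\T^m$, in the neck at $o$, of
$$
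\Bigl(\tfrac14e^{-2\psi}(h_{tt}+h_{\theta\theta}),\ \tfrac12e^{-2u_1}h_{11},\ \dots,\ \tfrac12e^{-2u_m}h_{mm}\Bigr).
$$
By invariance $Y_h(t)\in E$. Put $\mathcal Sh=e^{T/8}\bigl(Y_h(T/2),\partial_tY_h(T/2)\bigr)$, and define
$$
\mathcal D:\mathcal X\oplus\mathcal P\oplus\R\to\mathcal Y\oplus E\oplus E,\qquad
\mathcal D(h,c,\Lambda)=\bigl(Lh-Z(c)-\Lambda R^{-2}g,\ \mathcal Sh\bigr).
$$
This operator is uniformly bounded, by (\ref{weights}).

\begin{proposition}\label{linear}
For large $N$ and $|p|\le p_0$, the operator $\mathcal D$ is invertible and $\|\mathcal D^{-1}\|\le C$.
\end{proposition}

\begin{proof}
The operator $L$ is elliptic, self-adjoint and $G$-equivariant. So $\mathcal D$ has index zero by (\ref{count}), and it is enough to bound $\mathcal D$ from below. Schauder estimates on the balls $B_x$ give
$$
\|h\|_{\mathcal X}\le C\bigl(\|Lh\|_{\mathcal Y}+\sup|h|/w\bigr).
$$
If the proposition is false, there is therefore a sequence with $N\to\infty$ such that
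$$
\sup|h|/w+|c|+|\Lambda|=1,\qquad \mathcal D(h,c,\Lambda)\to0,\qquad\|h\|_{\mathcal X}\le C .
$$
We pass to subsequences freely. In this proof $(\xi,\eta,\zeta)$ denotes the limit of $c$, and $\Lambda_\infty$ the limit of $\Lambda$.

We take $C^2_{\rm loc}$ limits at the scale $\rho$, after unwrapping the circles and rescaling their coordinates. The one exception is the $x_1$-circle near a bolt, which is not unwrapped. In the cap and the neck at $o$, the steps in $x_1$ and $x_{i_0}$ move points by $o(\rho)$. This follows from (\ref{slow}), because $\tau_0/N$ and $e^{u^*_{i_0}}$ are $o(\mu)$. By (\ref{slow}) the same holds for all the steps when $t\to\infty$, and in the center. The limits of $h$ are therefore invariant under all translations in the corresponding variables. When this applies to every $x_i$, the reflections show that the limit has the form
\begin{equation}\label{split}
h^\circ+\var Y,
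\end{equation}
where $h^\circ$ is a trace-free tensor on the base surface and $Y$ is a function on it.

\emph{Step 1: the cap.} Here $h$ converges to a tensor $h_\infty$ on flat space whose components are periodic functions of $y$, defined away from the lattice. By (\ref{flat}) the Cartesian components of $h_\infty-\var{Y^{\rm cap}}$ are harmonic. They are $O(\rho^{-1/4})$ near the lattice, so the singularities are removable. They grow at most logarithmically, so they are constant. As $t\to\infty$ we have $h_\infty\to0$ and $Y^{\rm cap}=t\xi$. Hence $\xi=0$ and $h_\infty=0$.

\emph{Step 2: the center.} The limit has the form (\ref{split}) over $\Sigma\setminus\{\text{vertices}\}$, and it tends to zero at the vertices. We have $\nabla^*\nabla h^\circ=0$, so $h^\circ=0$ by the maximum principle. Extend $Y^{\rm cen}$ equivariantly to $\Sigma$. Each component of $\hat Y=Y-Y^{\rm cen}$ satisfies $\Delta\hat Y_i=-\Lambda_\infty$. Since $\xi=0$, we have $\hat Y=-(\eta r,\zeta)+o(1)$ at $o$.

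The components $\hat Y_1,\dots,\hat Y_m$ are bounded, so they have no flux at the vertices. Integration gives $\Lambda_\infty=0$, and these components are constant. By equivariance the constants are equal. Since $\sigma(\zeta)=0$, this forces $\zeta=0$. The harmonic function $\hat Y_0$ has the same flux at all $k$ vertices, and the total flux is zero. So $\eta=0$. Thus $Y$ is harmonic and tends to zero at the vertices, and $Y=0$.

We now know that $c\to0$ and $\Lambda\to0$. Hence $\|Lh\|_{\mathcal Y}\to0$, and there are points $x_N$ at which $|h|\ge w/2$. Rescale lengths by $\rho(x_N)^{-1}$ and divide $h$ by $w(x_N)$. The limit is a nonzero solution of $Lh_\infty=0$. By Steps 1 and 2 and by symmetry, we may assume that $x_N$ lies in the cap or the neck at $o$ and that one of the following cases occurs.

\emph{Case (a): $\rho(x_N)/\mu$ is bounded.} The limit space is the Schwarzschild manifold, times a line if $i_0$ is present, and $|h_\infty|=O(|y|^{-1/4})$. The steps and the reflection in $x_1$ give invariance under $O(2)$. The reflection in $x_{i_0}$ removes the mixed components along the line. The $dx_{i_0}^2$-component is a decaying harmonic function, so it vanishes. The group generated by $H_o$ and the reflections in $x_j$, $j\in J$, fixes no nonzero $y$. So $h_\infty=0$ by Lemma \ref{schw}.

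\emph{Case (b): $\rho(x_N)/\mu\to\infty$ and $\rho(x_N)\to0$.} The components of $h_\infty$ are harmonic on $\R^{\ell+2}\setminus\{0\}$ and bounded by $C|y|^{-1/4}$. They extend over the origin, and so they vanish.

\emph{Case (c): $t(x_N)\to\infty$ and $T-t(x_N)\to\infty$.} After translating $t$, the limit has the form (\ref{split}) over a cone $e^{2\beta't}(dt^2+d\theta^2)$, $t\in\R$, with $\frac12\le\beta'\le1$. If $|t(x_N)-T/2|\to\infty$, then $|h_\infty|$ is bounded on the whole cone by one of $Ce^{t/4}$ and $Ce^{-t/4}$. Otherwise we put the origin of $t$ at $T/2$, and $|h_\infty|\le Ce^{|t|/4}$.

In the polar orthonormal frame, $h^\circ$ is represented by a complex function $F$ with
$$
\partial_t^2F+(\partial_\theta+2i\beta')^2F=0 .
$$
By $H_o$-invariance only the modes $e^{ij\theta}$ with $j\in\nu\Z$ occur. Their growth rates are $\pm(j+2\beta')$, and $|j+2\beta'|\ge1$ because $\nu\ge3$. Hence $h^\circ=0$.

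The function $Y$ is harmonic on the cylinder, so the growth bound makes it an affine function of $t$. Either of the bounds $Ce^{\pm t/4}$ forces $Y=0$. In the remaining situation $\mathcal Sh\to0$ gives $Y(0)=\partial_tY(0)=0$, so again $Y=0$.

In each case $h_\infty=0$, which is a contradiction.
\end{proof}

\begin{theorem}\label{exist}
For every large $N$ there are $p\in\mathcal P$, a smooth $h\in\mathcal X$ and $\Lambda\in\R$ with
$$
|p|\le C\alpha^{2/5},\qquad \|h\|_{\mathcal X}+|\Lambda|\le C\alpha^{7/5},
$$
such that $g+h$ is a Ricci soliton on $M_N$ with constant $\Lambda R^{-2}$.
\end{theorem}

\begin{proof}
For fixed $p$ we first solve
\begin{equation}\label{gauged}
\Ric(g+h)+\delta^*_{g+h}(B_gh+df)-\Lambda R^{-2}(g+h)=Z(\alpha p+c),\qquad\mathcal Sh=0
\end{equation}
for $(h,c,\Lambda)$. By (\ref{linric}) this is the equation $\mathcal D(h,c,\Lambda)=-(\mathcal E+Q,0)$, where
$$
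Q=\Ric(g+h)-\Ric(g)-\Ric'(h)+(\delta^*_{g+h}-\delta^*_g)(B_gh+df)-\Lambda R^{-2}h .
$$
The map $Q$ vanishes at the origin. The term containing $df$ is of first order in $h$, with coefficients $O(\alpha)$ by (\ref{slow}). All the other terms are at least quadratic in $(h,\Lambda)$. By (\ref{weights}), on the ball of radius $\alpha$ the Lipschitz constant of $Q$, as a map into $\mathcal Y$, is at most
$$
C\alpha(1+\sup w)\le C\alpha^{3/4}.
$$
Propositions \ref{error} and \ref{linear} and the contraction principle give a unique solution in this ball. Its norm is at most $C\alpha^{7/5}$. In particular $\sup|h|_g\to0$. So $g+h$ is a metric, (\ref{gauged}) is elliptic, and $h$ is smooth.

For fixed $N$, the vector $c$ depends continuously on $p$. To see this, identify the manifolds for nearby values of $p$ equivariantly by stretching the necks. Then all the data in (\ref{gauged}) vary continuously in $C^\infty$. If $p_i\to p$, every subsequence of the corresponding solutions has a further subsequence converging in $C^2$. The limit solves (\ref{gauged}) for $p$ and has norm at most $C'\alpha^{7/5}<\alpha$. So it is the unique solution.

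Thus $p\mapsto-c/\alpha$ is continuous on $\{|p|\le p_0\}$. It is bounded by $C\alpha^{2/5}$, so for large $N$ it maps this ball into itself. By Brouwer's theorem it has a fixed point. There $\alpha p+c=0$, and (\ref{gauged}) is the soliton equation (\ref{soliton}).
\end{proof}

\section{Proofs of Theorems \ref{main} and \ref{poly}}\label{sec:proof}

\begin{proof}[Proof of Theorem \ref{poly}]
The statement is invariant under scaling $\Sigma$, so we keep the normalization of section \ref{sec:approx}. Take the solution in Theorem \ref{exist} and put $g_N=R^{-2}(g+h)$. This is a Ricci soliton with constant $\Lambda$.

\emph{The topology.} The manifold $M_N$ is obtained from $S^2\times\T^m$ by replacing $kN^\ell$ disjoint copies of $D^{\ell+2}\times S^1\times\T^{m-\ell-1}$ with $S^{\ell+1}\times D^2\times\T^{m-\ell-1}$. Since $\ell+2\ge3$, van Kampen's theorem shows that $\pi_1(M_N)$ is the quotient of $\Z^m$ by the classes of the circles which have been filled. As $H$ is transitive on the indices, every coordinate circle is filled at some vertex. So $M_N$ is simply connected.

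\emph{The limit.} The base metric of $R^{-2}g$ converges to $g_\Sigma$ on compact sets away from the vertices. By (\ref{slow}) we have $\log R\ge T/3-1\ge C^{-1}\alpha^{-2}$. The torus fibers over the necks and the center have $g$-diameter at most $Ne^{C/\alpha}\le e^{C'/\alpha}=o(R)$.

Fix $T_1>0$. In the metric $R^{-2}g$, every point of a cap, or of a neck with $t\le T-T_1$, lies within $Ce^{-T_1/3}+o(1)$ of the corresponding hypersurface $\{t=T-T_1\}$. The diameter of this hypersurface has the same bound. Since $\sup|h|_g\to0$, it follows that $(M_N,g_N)$ converges to $\Sigma$.

In particular the diameters are bounded, while $\Lambda\to0$. The gap theorem (\ref{gap}) now gives
\begin{equation}\label{einstein}
\Ric(g+h)=\Lambda R^{-2}(g+h)
\end{equation}
for large $N$. It remains to compute $\gamma_N=\Lambda$.

\emph{The Einstein constant.} Near $t=T/2$ we have $\Ric(g)=-\nabla^2f^K$. There (\ref{einstein}) and (\ref{weights}) give $\rho^2|\nabla^2f^K|\le Ce^{-T/8}$. The $\theta\theta$-component of $\nabla^2f^K$ is $\partial_t\psi^K\,\partial_tf^K$. Hence
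\begin{equation}\label{constraint}
|\sigma(a)-\varepsilon|\le Ce^{-T/8}.
\end{equation}

Let $\Omega$ be the base surface of the union of the center and the half necks $\{t\ge T/2\}$. Over $\Omega$ we have $g=g_B+\sum e^{2u_i}dx_i^2$, where $g_B$ and $u$ are independent of $x$, and
\begin{equation}\label{omega}
\rho|\nabla u|+\rho^2|\nabla^2u|\le C\alpha,\qquad \int_\Omega w\rho^{-2}\,dA\le C .
\end{equation}
Let $\tr_\T$ denote the $g$-trace over the torus directions, and put $W=e^{\sigma(u)-m\bar u}$. The Ricci eigenvalue of such a metric in the direction $x_i$ is
\begin{equation}\label{fiber}
-\Delta_Bu_i-\nabla\sigma(u)\cdot\nabla u_i .
\end{equation}
Summing over $i$ gives $W\tr_\T\Ric(g)=-\Delta_BW$.

We have $W=1$ on the center, and $W=e^{\chi(T-t)\sigma(a)(s(t)-s(T))}$ on the half necks. By (\ref{constraint}), $W$ is bounded and $\int_\Omega W\,dA=(1+o(1))R^2|\Sigma|$. Also
$$
\partial_tW(T/2)=(1+o(1))\frac{\varepsilon}{1+\varepsilon T}=(1+o(1))\,\beta\varepsilon .
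$$
The divergence theorem gives
\begin{equation}\label{flux}
\int_\Omega W\tr_\T\Ric(g)\,dA=(1+o(1))\,2\pi k\beta\varepsilon .
\end{equation}

We compute the same integral from (\ref{einstein}), which gives
\begin{equation}\label{expand}
\Ric(g)=\Lambda R^{-2}(g+h)-\Ric'(h)+O(\alpha^{14/5}w^2\rho^{-2}).
\end{equation}
Average this over $\T^m$. Since $g$ is invariant under the torus over $\Omega$, averaging replaces $h$ by its average $\bar h$. By the reflections, $\bar h=h_B+2\sum\dot u_ie^{2u_i}dx_i^2$ for a tensor $h_B$ and functions $\dot u_i$ on $\Omega$. Linearizing (\ref{fiber}) and using (\ref{omega}), we find
$$
\tr_\T\Ric'(\bar h)=-\Delta_B\sigma(\dot u)+O(\alpha^{12/5}w\rho^{-2}).
$$
Since $\rho|\nabla W|\le C\alpha$, an integration by parts gives
$$
\int_\Omega W\Delta_B\sigma(\dot u)\,dA=O(e^{-T/8})+O(\alpha^{12/5}).
$$
So (\ref{expand}) implies
$$
\int_\Omega W\tr_\T\Ric(g)\,dA=(1+o(1))\,m|\Sigma|\Lambda+O(\alpha^{12/5}).
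$$

Since $p\to0$, we have $\varepsilon=(1+o(1))\frac{\ell+1}{2\ell}\alpha^2$. Also $k\beta=k-2$. Comparison with (\ref{flux}) gives
$$
\Lambda=(1+o(1))\,\frac{\pi(k-2)(\ell+1)}{m\,\ell\,|\Sigma|}\,\alpha^2 .
$$
With (\ref{alpha}) this is (\ref{asymp}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $4\le n\le8$. By Theorem \ref{poly}, $\gamma_N>0$ for large $N$. The metric $\gamma_Ng_N$ has Einstein constant $1$ and diameter at most $C/\log N$. Every $n\ge9$ is a sum of integers between $4$ and $8$, and Riemannian products give the examples in those dimensions.

It remains to identify $M_N$ when $n=4$. It is obtained from $S^2\times\T^2$ by surgery on $4N$ circles in each of the two coordinate directions, with the product framings. The spin structure which bounds on both coordinate circles extends over all these surgeries. Surgery on one $x_1$-circle gives the boundary of $\bigl((S^2\times S^1)\setminus B^3\bigr)\times D^2$, which is $(S^1\times S^3)\#(S^2\times S^2)$. An $x_2$-circle generates the fundamental group of this manifold, and surgery on it gives $S^2\times S^2$. Each of the other $8N-2$ surgeries is performed on a simply connected manifold and has a spin result, so it adds one summand $S^2\times S^2$ \cite[Section 5.2]{GS}. Hence $M_N$ is diffeomorphic to the connected sum of $8N-1$ copies of $S^2\times S^2$.
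\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Scale a nontrivial compact shrinking soliton so that $\gamma=1$. Its product with a $j$-dimensional manifold from Theorem \ref{main} is again a nontrivial soliton with $\gamma=1$, and the diameter increases by an arbitrarily small amount. So $D_{n+j}\le D_n$. The soliton of Koiso and Cao \cite{Koiso,Cao} shows that $D_4<\infty$, and the lower bound is that of \cite{FS}.
\end{proof}

\end{document}
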